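\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{2}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Span}{span}

\title{Spiralling point defects of Oseen--Frank minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a point defect of a minimizer of the Oseen--Frank energy need not be asymptotically homogeneous. For an open set of elastic constants we construct a minimizer with one singular point, on which dilations act as non-trivial rotations. Its blow-ups form a circle, and none of them is homogeneous. For these constants there is therefore no monotonicity formula of the kind available for harmonic maps. The example bifurcates from the radial hedgehog when the ratio of the splay and twist constants crosses $15$. Its minimality follows from a nonlinear Hardy inequality, once the bend constant is large.
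\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\RR^{3}$ be a domain and let $k_{1},k_{2},k_{3}>0$ and $k_{4}\in\RR$. This article concerns the singularities of unit vector fields $u:\Omega\to\Sp$ which minimize the Oseen--Frank energy $\int_{\Omega}W(u)$, where
\[
W(u)=k_{1}(\dv u)^{2}+k_{2}(u\cdot\curl u)^{2}+k_{3}|u\times\curl u|^{2}+(k_{2}+k_{4})\big(\tr(\nabla u)^{2}-(\dv u)^{2}\big).
\]
This is the classical continuum model of a nematic liquid crystal. The first three terms measure splay, twist and bend, and singular points of $u$ represent defects. A \emph{blow-up} of $u$ at a point $a$ is a limit of the maps $u(a+\rho\,\cdot)$ along a sequence $\rho\to0$. It is \emph{homogeneous} if it is constant along rays from the origin.

When $k_{1}=k_{2}=k_{3}$, minimizers are harmonic maps, and their defects are well understood. Schoen and Uhlenbeck \cite{SU} used the monotonicity formula to show that blow-ups are homogeneous and that singular points are isolated. Simon \cite{Simon} proved that the blow-up is unique, and Brezis, Coron and Lieb \cite{BCL} identified it, up to an orthogonal transformation, as the \emph{hedgehog} $h(x)=x/|x|$.

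For general constants, Hardt, Kinderlehrer and Lin \cite{HKL1,HKL2} proved that the singular set has vanishing one-dimensional measure. They also bounded the scaled energy, so that blow-ups exist. However, no monotonicity formula has been found, and to our knowledge it has remained open since their work whether blow-ups are homogeneous, and whether they are unique. We refer to \cite{Ball} for a survey.

Previous work on the shape of defects has concentrated on homogeneous models. The hedgehog is a critical point for all constants, and it is minimizing if $k_{1}\le k_{2}$ \cite{Lin,Ou}. It is stable precisely when $8(k_{2}-k_{1})+k_{3}\geq0$ \cite{Helein,CT,KO}. Bousquet and Lamy \cite{BL} recently extended its minimality to a range of constants with $k_{1}>k_{2}$. Other homogeneous critical points were constructed by Nguyen \cite{Nguyen}. We show here that homogeneous models do not suffice: both questions above have a negative answer.

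\subsection{Main Results}
Let $R_{\alpha}$ be the rotation by the angle $\alpha$ about the $x_{3}$-axis. For $S\in O(3)$ and a vector field $u$, put $S_{*}u(x)=Su(S^{-1}x)$. We call $n\in H^{1}_{\rm loc}(\RR^{3},\Sp)$ a \emph{strict minimizer} if, in every ball, it has strictly less energy than any other $H^{1}$ unit vector field with the same boundary values.

\begin{theo}\label{theo:main}
There is $\Lambda_{0}>0$ such that for every $\Lambda>\Lambda_{0}$ there is $\eta>0$ with the following property. If
\[
15<\frac{k_{1}}{k_{2}}<15+\eta,\qquad \Lambda_{0}\leq\frac{k_{3}}{k_{1}}\leq\Lambda,
\]
then there are a number $\tau\neq0$ and a strict minimizer $n$, real analytic on $\RR^{3}\setminus\{0\}$ and of degree one about the origin, such that
\begin{equation}\label{eq:spiral}
n(\rho\,\cdot)=(R_{\tau\log\rho})_{*}n\qquad\text{for all }\rho>0.
\end{equation}
The field $n$ is not axially symmetric about the $x_3$-axis. Its blow-ups at the origin form the circle $\{(R_{\alpha})_{*}n:\alpha\in\RR\}$, and none of them is homogeneous.
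\end{theo}

By \eqref{eq:spiral}, $n$ is invariant under the dilation by $e^{2\pi/|\tau|}$. A monotone periodic function is constant, so we obtain the following.

\begin{coro}
Let the constants be as in Theorem \ref{theo:main}. There is no real-valued quantity $\Theta(u,\rho)$, defined for minimizers $u$ on $\RR^{3}$ and radii $\rho>0$, which satisfies $\Theta(u(\sigma\,\cdot),\rho)=\Theta(u,\sigma\rho)$, is monotone in $\rho$, and is constant in $\rho$ only when $u$ is homogeneous.
\end{coro}

White \cite{White} constructed minimizing harmonic maps with non-unique blow-ups, using a specially designed non-analytic target; there, each blow-up is homogeneous. Here the target is the round sphere and the only freedom is the choice of two ratios of constants. Our phenomenon also differs from the spiralling field lines of the twisted hedgehogs in \cite{PV}, which occur when $h$ is unstable. We note that $\Lambda_{0}$ is not explicit, and that we do not decide whether singular points are always isolated.

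The theorem combines two independent statements. The first says that when bend is expensive, odd solutions near the hedgehog are automatically minimizing. Closeness is measured in a scale-invariant norm (Definition \ref{defi:close}).

\begin{theo}\label{theo:min}
For every $\kappa_{*}\in(0,1)$ there is $\beta_{0}>0$ such that for every $\beta_{1}\geq\beta_{0}$ there is $\delta>0$ with the following property. Suppose that $\kappa_{*}\leq k_{2}/k_{1}\leq1$ and $\beta_{0}\leq(k_{3}-k_{2})/k_{1}\leq\beta_{1}$. If $n$ solves the Euler--Lagrange equation on $\RR^{3}\setminus\{0\}$, is $\delta$-close to $h$, and satisfies $n(-x)=-n(x)$, then $n$ is a strict minimizer.
\end{theo}

The second supplies the solutions.

\begin{prop}\label{prop:exist}
There are $t_{0},\epsilon_{0},\mu_{0},C>0$ and a continuous function $\mu\leq-\mu_{0}$ on $[0,t_{0}]\times[0,\epsilon_{0}]$ such that the following holds for $0<t\leq t_{0}$ and $0<\epsilon\leq\epsilon_{0}$. For the constants
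\[
k_{1}=1,\qquad k_{2}=\tfrac1{15}+t^{2}\mu(t,\epsilon),\qquad k_{3}=k_{2}+\epsilon^{-1},
\]
the Euler--Lagrange equation has an odd solution on $\RR^{3}\setminus\{0\}$ which is $Ct$-close to $h$, satisfies \eqref{eq:spiral} for some $\tau\ne0$, and is not axially symmetric about the $x_3$-axis.
\end{prop}

\subsection{Outline of the proof of Theorem \ref{theo:main}}
The ratio $k_{1}/k_{2}$ determines whether the hedgehog has homogeneous Jacobi fields, while a large value of $k_{3}$ makes it stable whatever that ratio is. Thus a bifurcation can take place among minimizers.

\smallskip\noindent{\it Step 1.}
We show that a field without bend which is asymptotic to $h$ is a translate of $h$ (Lemma \ref{lemm:rigid}). By compactness, this improves Hardy's inequality for the difference of two unit vector fields, provided the center is chosen optimally (Proposition \ref{prop:hardy}). Theorem \ref{theo:min} then follows from an exact expansion of the energy. Optimizing over the symmetry group before applying compactness is the scheme of Bianchi and Egnell \cite{BE}.

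\smallskip\noindent{\it Step 2.}
Under the symmetry \eqref{eq:spiral}, the Euler--Lagrange equation becomes an equation on $\Sp$. After a rescaling it extends analytically to $k_{3}=\infty$, where it is quadratic (Lemma \ref{lemm:sphere}).

\smallskip\noindent{\it Step 3.}
At $k_{1}=15k_{2}$ the kernel is described by spherical harmonics of degree five. A Lyapunov--Schmidt reduction gives a branch of solutions which combines a zonal and a sectoral harmonic (Lemma \ref{lemm:branch}). See \cite{CLM} for the general theory of bifurcation with $O(3)$ symmetry.

\smallskip\noindent{\it Step 4.}
No symmetry of this branch reverses the sense of rotation about the axis. For a generic equivariant equation such a branch drifts along its group orbit \cite{Krupa}. Our equation is fixed, so the drift must be computed. It first appears at fourth order, and we show that it is non-zero (Lemma \ref{lemm:drift}).

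\subsection{Structure of the article}
Section \ref{sec:prelim} sets up notation. Theorem \ref{theo:min} is proved in Section \ref{sec:min}. Proposition \ref{prop:exist} and Theorem \ref{theo:main} are proved in Section \ref{sec:spiral}. Appendix \ref{app} evaluates the polynomial integrals used there.

\section{Definitions and Preliminaries}\label{sec:prelim}

The integral of the last term of $W$ depends only on the boundary values \cite{HKL1}, so we may take $k_{4}=0$. We also normalize
\[
k_{1}=1,\qquad k_{2}=\kappa,\qquad k_{3}=\kappa+\beta.
\]
Write $\cB(u)=u\cdot\nabla u=-u\times\curl u$ for the bend vector. Since $|\nabla u|^{2}=\tr(\nabla u)^{2}+|\curl u|^{2}$,
\[
W(u)=\kappa|\nabla u|^{2}+(1-\kappa)(\dv u)^{2}+\beta|\cB(u)|^{2}.
\]
The Euler--Lagrange equation is
\begin{equation}\label{eq:EL}
\cT(n):=\kappa\Delta n+(1-\kappa)\nabla\dv n+\beta\mathcal M(n)=-\lambda n
\end{equation}
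for some function $\lambda$, where, with $\cB=\cB(n)$,
\begin{equation}\label{eq:M}
\mathcal M(n)=n\cdot\nabla\cB+(\dv n)\cB-\textstyle\sum_{j}\cB_{j}\nabla n_{j}.
\end{equation}
Put $r=|x|$. The hedgehog has $\cB(h)=0$ and solves \eqref{eq:EL} with $\lambda=2/r^{2}$.

Let $\dot H^{1}$ be the space of fields $v\in L^{6}(\RR^{3})$ with $\nabla v\in L^{2}(\RR^{3})$, and let $\|\cdot\|$ be the $L^{2}(\RR^{3})$ norm. On $\dot H^{1}$ we have the Hardy and Sobolev inequalities $\|v/r\|\leq2\|\nabla v\|$ and $\|v\|_{L^{6}}\leq C\|\nabla v\|$. We write $n_{a}(x)=n(x-a)$.

\begin{defi}\label{defi:close}
A field $n\in C^{2}(\RR^{3}\setminus\{0\},\Sp)$ is \emph{$\delta$-close} to $h$ if
\[
|n-h|+r|\nabla(n-h)|+r^{2}|\nabla^{2}(n-h)|\leq\delta.
\]
\end{defi}

We always assume $\delta\leq\frac14$. Such a field satisfies $|\cB(n)|+r|\nabla\cB(n)|\leq C\delta/r$. Treating the regions $r\leq2|a|$ and $r\geq2|a|$ separately, we find that $n-n_{a}\in\dot H^{1}$ and
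\begin{equation}\label{eq:transl}
\|\nabla(n-n_{a})\|^{2}\leq C|a|,\qquad\|\cB(n)-\cB(n_{a})\|^{2}\leq C\delta^{2}|a|.
\end{equation}

On $\Sp$ we use the longitude $\theta$ and the height $z$, and $\av{\,\cdot\,}$ denotes the average. For a tangent field $V$ we put $JV(\omega)=\omega\times V(\omega)$ and $\curl V=-\dv JV$. Every such field has the form $V=J\nabla\psi+\nabla\phi$, and then $\curl V=\Delta\psi$ and $\dv V=\Delta\phi$. We set
\[
\partial_{\theta}V=-\tfrac{d}{d\alpha}\big|_{\alpha=0}(R_{\alpha})_{*}V=J\nabla\psi_{\theta}+\nabla\phi_{\theta}.
\]
The Poisson bracket is $\{\psi,\phi\}=J\nabla\psi\cdot\nabla\phi=\psi_{\theta}\phi_{z}-\psi_{z}\phi_{\theta}$. The average $\av{\chi\{\psi,\phi\}}$ is antisymmetric in its three arguments.

\section{A nonlinear Hardy inequality and minimality}\label{sec:min}

We begin with the fields that have no bend. The proof uses the Jacobian field $D$ of \cite{BCL}.

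\begin{lemm}\label{lemm:rigid}
Let $u:\RR^{3}\to\Sp$ satisfy $u-h\in\dot H^{1}$ and $\cB(u)=0$. Then $u=h_{a}$ for some $a\in\RR^{3}$.
\end{lemm}

\begin{proof}
Put $v=u-h$, $w=rv$ and $g=|\nabla v|+|v|/r\in L^{2}(\RR^{3})$. We have $v\cdot h=-\frac12|v|^{2}$ and
\[
0=\cB(u)=\partial_{r}v+\frac{v-(v\cdot h)h}{r}+v\cdot\nabla v.
\]
Thus $\partial_{r}w=-\frac12|v|^{2}h-w\cdot\nabla v$, and
\begin{equation}\label{eq:ray}
|\partial_{r}w|\leq g|w|.
\end{equation}
In particular $\int_{\Sp}\int_{R}^{\infty}|\partial_{r}w|\,dr\,d\omega\leq\int_{r>R}g^{2}\,dx$. Hence $w(r\omega)$ converges as $r\to\infty$, in $L^{1}(\Sp)$ and almost everywhere, to a field $w_{\infty}(\omega)$. This field is tangent to $\Sp$, because $w\cdot h=-|w|^{2}/2r$.

Next we identify $w_{\infty}$. Let $D_{i}=\frac12\sum_{j,k}\varepsilon_{ijk}\,u\cdot(\partial_{j}u\times\partial_{k}u)$ be the vector field dual to the pull-back $u^{*}dA$ of the area form. As $u\cdot\nabla u=0$, the vector $u$ lies in the kernel of this form, so $D$ is parallel to $u$. If $\varphi\in C^{\infty}(\Sp)$ has zero mean, then $\varphi\,dA=d\sigma$ for a smooth one-form $\sigma$. Extending $\sigma$ to $\RR^{3}$ and mollifying $u$ gives $u^{*}d\sigma=d(u^{*}\sigma)$. Therefore $\dv(\varphi(u)D)=0$ in distributions.

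Let $\xi=(\xi_{1},\xi_{2},\xi_{3})$ be a smooth tangent field on $\Sp$ with zero mean. Let $\zeta_{R}=\zeta(r/R)$, where $\zeta$ is smooth, non-increasing, equal to $1$ on $[0,1]$ and equal to $0$ on $[2,\infty)$. Test the equation $\dv(\xi_{j}(u)D)=0$ with $x_{j}\zeta_{R}$ and sum over $j$. Since $\xi(u)\cdot D=0$ and $x\cdot\xi(u)=-w\cdot\xi(u)$, we get
\[
\int(w\cdot\xi(u))\,D\cdot\nabla\zeta_{R}=0.
\]
Now $\xi_{j}(u)D=\xi_{j}(h)h/r^{2}+O(g/r+g^{2})$, and the error contributes at most $C\int_{r>R}g^{2}$. Letting $R\to\infty$ gives $\int_{\Sp}w_{\infty}\cdot\xi=0$. A tangent field has zero mean exactly when it is orthogonal to all the fields $a^{\top}=a-(a\cdot\omega)\omega$, $a\in\RR^{3}$. Consequently $w_{\infty}=-a^{\top}$ for some $a$.

The field $\tilde u=u(\cdot+a)$ also satisfies the hypotheses of the lemma; denote its associated quantities by $\tilde v,\tilde w,\tilde g$. As $R\to\infty$ we have $Rv(Rx)\to w_{\infty}(x/r)/r$ in $L^{1}_{\rm loc}(\RR^{3}\setminus\{0\})$. Hence
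\[
R\tilde v(Rx)=Rv\big(R(x+a/R)\big)+R\big(h(x+a/R)-h(x)\big)\longrightarrow\frac{w_{\infty}+a^{\top}}{r}=0
\]
in the same sense, so $\tilde w_{\infty}=0$. By the Cauchy--Schwarz inequality, $\int_{\rho}^{\infty}\tilde g(r\omega)\,dr<\infty$ for almost every $\omega$ and all $\rho>0$. Applying Gronwall's inequality to \eqref{eq:ray}, inwards from infinity along each such ray, gives $\tilde w=0$.
\end{proof}

Let $n$ be $\delta$-close to $h$, and let $u$ be a unit vector field with $u-n\in\dot H^{1}$. Define
\[
H(a)=\int\frac{|u-n_{a}|^{2}}{|x-a|^{2}}.
\]
This function is finite, and it is lower semicontinuous by Fatou's lemma. On the ball of radius $|a|/4$ about $a/2$ we have $|n-n_{a}|\geq1$, so $H(a)^{1/2}\geq c|a|^{1/2}-2\|\nabla(u-n)\|$. Thus $H$ attains its minimum. We say that $u$ is \emph{centered} with respect to $n$ if the minimum is attained at $a=0$. This can always be arranged by translating $u$.

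\begin{prop}\label{prop:hardy}
For every $\vartheta>0$ there are $\delta,K>0$ such that the following holds. If $n$ is $\delta$-close to $h$, $v=u-n\in\dot H^{1}$, and the unit vector field $u$ is centered with respect to $n$, then
\begin{equation}\label{eq:hardy}
\|v/r\|^{2}\leq\vartheta\|\nabla v\|^{2}+K\|\cB(u)-\cB(n)\|^{2}.
\end{equation}
\end{prop}

\begin{proof}
We first prove an estimate that does not require centering. With $g=|\nabla v|+|v|/r$, the identity $v\cdot n=-\frac12|v|^{2}$ gives
\[
\cB(u)-\cB(n)=n\cdot\nabla v+v\cdot\nabla n+v\cdot\nabla v=\partial_{r}v+\frac vr+O\big((\delta+|v|)g\big).
\]
We multiply this by $(1-\zeta_{R})v/r$ and integrate. Since $\dv(h/r)=r^{-2}$,
\[
\int(1-\zeta_{R})\Big(\partial_{r}v+\frac vr\Big)\cdot\frac vr=\frac12\int(1-\zeta_{R})\frac{|v|^{2}}{r^{2}}+\frac12\int\partial_{r}\zeta_{R}\,\frac{|v|^{2}}{r}.
\]
H\"older's inequality gives $\int_{r>R}|v|^{4}r^{-2}\leq CR^{-1}\|v\|_{L^{6}}^{4}$. Therefore, for every $R>0$,
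\begin{equation}\label{eq:ext}
\|v/r\|^{2}\leq C\int_{r<2R}\frac{|v|^{2}}{r^{2}}+C\|\nabla v\|\,\|\cB(u)-\cB(n)\|+C\delta\|\nabla v\|^{2}+CR^{-1/2}\|\nabla v\|^{3}.
\end{equation}

Suppose that \eqref{eq:hardy} fails, with $\delta=1/j$ and $K=j$, for a pair $n^{j}$, $u^{j}=n^{j}+v^{j}$. The hypotheses are invariant under dilations, and the three terms in \eqref{eq:hardy} scale in the same way. So we may assume that
\[
\|v^{j}/r\|=1,\qquad\|\nabla v^{j}\|^{2}\leq\vartheta^{-1},\qquad\|\cB(u^{j})-\cB(n^{j})\|\to0.
\]
Along a subsequence, $u^{j}$ converges almost everywhere and weakly in $H^{1}_{\rm loc}$ to a unit vector field $u$ with $u-h\in\dot H^{1}$. Then $\cB(u^{j})\rightharpoonup\cB(u)$ and $\cB(n^{j})\to0$ in $L^{2}_{\rm loc}$. Hence $\cB(u)=0$, and $u=h_{a}$ by Lemma \ref{lemm:rigid}.

Put $\tilde u^{j}=u^{j}(\cdot+a)$ and $\tilde v^{j}=\tilde u^{j}-n^{j}$. By \eqref{eq:transl}, $\|\nabla\tilde v^{j}\|$ is bounded and $\|\cB(\tilde u^{j})-\cB(n^{j})\|\to0$. Moreover, $|\tilde v^{j}|\leq2$ and $\tilde v^{j}\to0$ almost everywhere. Apply \eqref{eq:ext} to $\tilde v^{j}$, and let first $j\to\infty$ and then $R\to\infty$. We obtain $\|\tilde v^{j}/r\|\to0$. But $u^{j}$ is centered, so $\|\tilde v^{j}/r\|\geq\|v^{j}/r\|=1$. This is a contradiction.
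\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:min}]
Apply Proposition \ref{prop:hardy} with $\vartheta=\kappa_{*}/12$, and put $\beta_{0}=3K$. Take a competitor in a ball and extend it by $n$ to $\RR^{3}$. Translate it so that it is centered with respect to $n$, and call the result $u$. Then $u=n_{a}$ outside a compact set, for some $a$, and the energy difference to be estimated is
\[
\mathcal E=\int\big(W(u)-W(n_{a})\big).
\]

Since $n$ is odd, $W(n)$ is even, while $\nabla\zeta_{R}$ is odd. Thus, as $R\to\infty$,
\[
\int\zeta_{R}\big(W(n_{a})-W(n)\big)=\int(a\cdot\nabla\zeta_{R})W(n)+O(R^{-1})=O(R^{-1}).
\]
It follows that $\mathcal E=\lim_{R\to\infty}\int\zeta_{R}(W(u)-W(n))$. With $v=u-n$ we have the pointwise identity
\[
W(u)-W(n)=\ell(v)+\kappa|\nabla v|^{2}+(1-\kappa)(\dv v)^{2}+\beta|\cB(u)-\cB(n)|^{2}+2\beta\,\cB(n)\cdot(v\cdot\nabla v),
\]
where
\[
\ell(v)=2\kappa\nabla n\cdot\nabla v+2(1-\kappa)\dv n\dv v+2\beta\,\cB(n)\cdot(n\cdot\nabla v+v\cdot\nabla n).
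\]
By \eqref{eq:EL},
\[
\int\ell(\zeta_{R}v)=2\int\lambda\zeta_{R}\,n\cdot v=-\int\lambda\zeta_{R}|v|^{2}.
\]
The origin makes no contribution to this integration by parts, since $v$ is bounded and $|\nabla n|\leq C/r$.

The difference $\ell(\zeta_{R}v)-\zeta_{R}\ell(v)$ is bilinear in $v$ and $\nabla\zeta_{R}$, with even coefficients of size $O(1/r)$. For large $r$ we have $v=-a\cdot\nabla n+O(r^{-2})$, and $a\cdot\nabla n$ is even. So the integral of this difference is also $O(R^{-1})$. We conclude that
\[
\mathcal E=\int\Big(\kappa|\nabla v|^{2}+(1-\kappa)(\dv v)^{2}+\beta|\cB(u)-\cB(n)|^{2}+2\beta\,\cB(n)\cdot(v\cdot\nabla v)-\lambda|v|^{2}\Big).
\]

Decrease $\delta$, depending on $\kappa_{*}$ and $\beta_{1}$, so that $\lambda\leq3/r^{2}$. By Hardy's inequality we may also ensure that the integral of the fourth term is at least $-\frac{\kappa_{*}}{4}\|\nabla v\|^{2}$. Then \eqref{eq:hardy} gives
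\[
\mathcal E\geq\frac{\kappa_{*}}2\|\nabla v\|^{2}.
\]
If $\mathcal E=0$, then $u=n$, so $n=n_{a}$ outside a compact set. If $a\neq0$, this makes $n$ periodic along distant lines parallel to $a$, which is incompatible with $|n-h|\leq\frac14$. Hence $a=0$, and the original competitor equals $n$.
\end{proof}

\section{Spiralling solutions}\label{sec:spiral}

Throughout this section $\beta=1/\epsilon$.

\subsection{Reducing the equation to the sphere}

Given a tangent field $V$ on $\Sp$ and $c\in\RR$, define
\begin{equation}\label{eq:ansatz}
n=\frac{h+\epsilon Y}{\sqrt{1+\epsilon^{2}|Y|^{2}}},\qquad Y(r\omega)=-\big((R_{\epsilon c\log r})_{*}V\big)(\omega).
\end{equation}
This field satisfies \eqref{eq:spiral} with $\tau=\epsilon c$. Let $P_{n}$ and $P_{h}$ be the orthogonal projections onto $n^{\perp}$ and $h^{\perp}$. Since $n\cdot h>0$, and by the symmetry \eqref{eq:spiral}, $n$ solves \eqref{eq:EL} if and only if
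\[
\cG(V,\kappa,c,\epsilon):=-\epsilon^{-1}P_{h}P_{n}\cT(n)\big|_{\Sp}
\]
vanishes. We have $\cG(0,\kappa,c,\epsilon)=0$. The map $\cG$ commutes with $(R_{\alpha})_{*}$ and $(-I)_{*}$, and when $c=0$ it commutes with all of $O(3)$. Put
\[
\cL_{\kappa}V=\nabla\dv V+\kappa J\nabla\curl V+2V,\qquad N(U,V)=(\dv U)V+(\curl U)JV.
\]

\begin{lemm}\label{lemm:sphere}
The map $\cG$ extends analytically across $\epsilon=0$, as a map from a neighborhood of $(0,\frac1{15},0,0)$ in $C^{2,1/2}\times\RR^{3}$ to $C^{0,1/2}$. It satisfies
\begin{equation}\label{eq:limit}
\cG(V,\kappa,c,0)=\cL_{\kappa}V-N(V,V)-c\,\partial_{\theta}V.
\end{equation}
Moreover, $D_{V}\cG(0,\kappa,0,\epsilon)=\cL_{\kappa}$ for all $\epsilon$.
\end{lemm}

\begin{proof}
We have $r\partial_{r}Y=-\epsilon c\,\partial_{\theta}Y$. Hence, on $\Sp$, the two-jet of $n$ is an analytic function of $\epsilon$, $c$ and the two-jet of $V$. Thus $\epsilon^{2}\cG$ is analytic, and it suffices to expand in $\epsilon$. On the right-hand sides of the displayed formulas below, derivatives of $Y$ are taken on $\Sp$.

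The tangential part of the componentwise Laplacian of a tangent field $Y$ is $\nabla\dv Y+J\nabla\curl Y$. Also $P_{n}\Delta n=\Delta n+|\nabla n|^{2}n$, $r\dv n=2+\epsilon\dv_{\Sp}Y+O(\epsilon^{2})$ and $P_{n}h=-\epsilon Y+O(\epsilon^{2})$. These give
\begin{align*}
P_{h}P_{n}\Delta n&=\epsilon(\nabla\dv Y+J\nabla\curl Y+2Y)+O(\epsilon^{2}),\\
P_{h}P_{n}\nabla\dv n&=\epsilon(\nabla\dv Y+2Y)+O(\epsilon^{2}).
\end{align*}
So the first two terms of $\cT(n)$ contribute $\epsilon\cL_{\kappa}Y+O(\epsilon^{2})$.

For the bend term, write $\cB(n)=A/r$. Then $A=\epsilon Y+O(\epsilon^{2})$ and $r\partial_{r}A=-\epsilon c\,\partial_{\theta}A$. Also $A\cdot h=-A\cdot(n-h)=O(\epsilon^{2})$. In \eqref{eq:M} keep $\cB$ fixed and split $n=h+(n-h)$. At $r=1$, the summand $h$ contributes
\begin{equation}\label{eq:cancel}
(\partial_{r}A-A)+2A-P_{h}A=\partial_{r}A+(A\cdot h)h.
\end{equation}
The summand $n-h$ contributes a vector of size $O(\epsilon^{2})$ with tangential part
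\[
\epsilon^{2}\big(\nabla_{Y}Y+(\dv Y)Y-\tfrac12\nabla|Y|^{2}\big)+O(\epsilon^{3})=\epsilon^{2}N(Y,Y)+O(\epsilon^{3}).
\]
Altogether,
\[
P_{h}P_{n}\cT(n)=\epsilon\big(\cL_{\kappa}Y+N(Y,Y)-c\,\partial_{\theta}Y\big)+O(\epsilon^{2}).
\]
Since $Y=-V$ on $\Sp$, this proves analyticity and \eqref{eq:limit}. When $c=0$, the field $n$ depends only on $\epsilon V$, and \eqref{eq:cancel} shows that $\mathcal M(n)$ vanishes to second order at $V=0$. This proves the last assertion.
\end{proof}

\subsection{Solving the projected equation}

We now restrict to fields invariant under the group generated by $R_{2\pi/5}$ and $-I$. These are the fields $J\nabla\psi+\nabla\phi$ with $\psi$ odd, $\phi$ even, and both invariant under $R_{2\pi/5}$. The operator $\cL=\cL_{1/15}$ is elliptic and self-adjoint, and
\[
\cL(J\nabla\psi+\nabla\phi)=\tfrac1{15}J\nabla(\Delta+30)\psi+\nabla(\Delta+2)\phi.
\]
The operator $\Delta+2$ is invertible on even functions. Let $\cH_{j}$ be the space of spherical harmonics of degree $j$, and put $s=1-z^{2}$. In our symmetry class the kernel of $\cL$ is $J\nabla\mathcal K$, where $\mathcal K\subset\cH_{5}$ is spanned by
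\[
p=63z^{5}-70z^{3}+15z,\qquad e=s^{5/2}\cos5\theta,\qquad f=s^{5/2}\sin5\theta.
\]
Let $\Pi$ be the $L^{2}$ projection onto this kernel. It commutes with $\cL_{\kappa}$ and $\partial_{\theta}$.

By the analytic implicit function theorem, near $(0,\frac1{15},0,0)$ the equation $(1-\Pi)\cG=0$ has a unique small solution $V=V(\psi,\kappa,c,\epsilon)$ with $\Pi V=J\nabla\psi$, $\psi\in\mathcal K$. It depends analytically on its arguments. What remains is the equation $\mathcal R(\psi,\kappa,c,\epsilon)=0$, where $\mathcal R\in\mathcal K$ is defined by $\Pi\cG(V,\kappa,c,\epsilon)=J\nabla\mathcal R$.

We first expand at $\epsilon=0$. Fix $\psi\in\mathcal K$ and put
\[
\Phi=(\Delta+2)^{-1}\psi^{2}.
\]
By \eqref{eq:limit}, locally uniformly in $\psi,\mu,\gamma$,
\begin{equation}\label{eq:expand}
V\big(t\psi,\tfrac1{15}+t^{2}\mu,t^{2}\gamma,0\big)=tV_{1}+t^{2}V_{2}+t^{3}V_{3}+O(t^{4}).
\end{equation}
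Here $V_{1}=J\nabla\psi$. As $N(V_{1},V_{1})=15\nabla\psi^{2}$, we have $V_{2}=15\nabla\Phi$. The terms of order $t^{3}$ involving $\mu$ and $\gamma$ lie in the kernel, so $\cL V_{3}=(1-\Pi)N_{3}$, where
\begin{equation}\label{eq:N3}
N_{3}=N(V_{1},V_{2})+N(V_{2},V_{1})=J\nabla(5\psi^{3}-30\Phi\psi)-420\,\psi J\nabla\Phi.
\end{equation}
For any smooth function $Q$, integration by parts gives
\begin{align}
\av{N_{3}\cdot J\nabla Q}&=-\av{(5\psi^{3}-30\Phi\psi)\Delta Q}-420\av{\psi\nabla\Phi\cdot\nabla Q},\label{eq:pair1}\\
\av{\psi\nabla\Phi\cdot\nabla Q}&=-\av{\Phi\psi\,(14Q+\tfrac12\Delta Q)}-\tfrac12\av{\psi^{3}Q}.\label{eq:pair2}
\end{align}
For the second identity we used $2\nabla\Phi\cdot\nabla Q=\Delta(\Phi Q)-\Phi\Delta Q-Q\Delta\Phi$. Taking $Q\in\mathcal K$, we see that $\Pi N_{3}=J\nabla C_{0}(\psi)$, where $C_{0}(\psi)$ is the $L^{2}$ projection of $12\psi^{3}-44\Phi\psi$ onto $\mathcal K$. We show in Appendix \ref{app} that
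\begin{equation}\label{eq:cubic}
C_{0}(p+be)=\frac{640}{4199}\Big(\big(553-\tfrac{22}{9}b^{2}\big)\,p+\big(-77+\tfrac{248}{9}b^{2}\big)\,be\Big).
\end{equation}

\begin{lemm}\label{lemm:branch}
There are analytic functions $b,\mu,\gamma$ of $(t,\epsilon)$, defined near $(0,0)$, such that
\[
\mathcal R\big(t(p+be),\tfrac1{15}+t^{2}\mu,t^{2}\gamma,\epsilon\big)=0.
\]
They satisfy $b(0,0)=\sqrt{21}$, $\mu(0,0)<0$, and $\gamma(0,\epsilon)=0$ for all small $\epsilon$.
\end{lemm}

\begin{proof}
The quadratic Taylor term of $\cG(\cdot,\frac1{15},0,\epsilon)$ is $SO(3)$-equivariant. The symmetric square of $\cH_{5}$ is $\cH_{0}\oplus\cH_{2}\oplus\dots\oplus\cH_{10}$, which does not contain $\cH_{5}$. Hence $\mathcal R(\cdot,\frac1{15},0,\epsilon)$ has no quadratic term. Together with Lemma \ref{lemm:sphere}, this shows that
\[
-t^{-3}\,\mathcal R\big(t\psi,\tfrac1{15}+t^{2}\mu,t^{2}\gamma,\epsilon\big)
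\]
extends analytically to $t=0$. Its value there has the form
\begin{equation}\label{eq:reduced}
30\mu\psi+\gamma L_{\epsilon}\psi+C_{\epsilon}(\psi),
\end{equation}
where $L_{\epsilon}$ is linear, $L_{0}=\partial_{\theta}$, and $C_{\epsilon}$ is a cubic map which agrees with $C_{0}$ at $\epsilon=0$.

Take $\psi=p+be$ and $\epsilon=0$. The $f$-component of \eqref{eq:reduced} is $-5b\gamma$. By \eqref{eq:cubic}, for $b\neq0$ the other two components vanish if and only if
\[
-30\mu=\frac{640}{4199}\big(553-\tfrac{22}9b^{2}\big),\qquad 630-30b^{2}=0.
\]
So there is a non-degenerate zero in the variables $(b,\mu,\gamma)$, with $b=\sqrt{21}$, $\mu<0$ and $\gamma=0$. The implicit function theorem gives the required functions.

The reflection $\theta\mapsto-\theta$ preserves our symmetry class. Its action on the kernel sends $\psi(\theta,z)$ to $-\psi(-\theta,z)$. The map $C_{\epsilon}$ commutes with this action and is odd, so it preserves $\Span\{p,e\}$. Thus, at $t=0$ and $\gamma=0$, the $f$-component of \eqref{eq:reduced} vanishes for every $\epsilon$, and the other two equations can be solved for $(b,\mu)$. By uniqueness, $\gamma(0,\epsilon)=0$.
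\end{proof}

\subsection{Computing the rate of rotation}

\begin{lemm}\label{lemm:drift}
We have $\partial_{t}\gamma(0,0)\neq0$.
\end{lemm}

\begin{proof}
Set $\epsilon=0$, $\psi=p+b(t,0)e$ and $\chi=\psi_{\theta}$. Let $V$ be the solution given by Lemma \ref{lemm:branch}, and pair the equation $\cL_{\kappa}V=N(V,V)+t^{2}\gamma\,\partial_{\theta}V$ with $J\nabla\chi$. Since $\Pi V=tJ\nabla\psi$ and $\av{\psi\chi}=0$, we obtain
\[
0=\av{N(V,V)\cdot J\nabla\chi}+30t^{3}\gamma\av{\chi^{2}}.
\]
Insert \eqref{eq:expand}. The term of order $t^{2}$ vanishes because $N(V_{1},V_{1})$ is a gradient. The term of order $t^{3}$ vanishes because $C_{0}(\psi)$ is orthogonal to $\chi=-5bf$. So it suffices to show that
\[
\mathcal D=\av{\big(N(V_{1},V_{3})+N(V_{3},V_{1})+N(V_{2},V_{2})\big)\cdot J\nabla\chi}
\]
is non-zero when $b=\sqrt{21}$. For this value of $b$, $C_{0}(\psi)$ is a multiple of $\psi$.

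Write $V_{3}=J\nabla\psi_{3}+\nabla\phi_{3}$. Put $q=\{\chi,\psi\}$, and let $Q$ solve $\Delta Q=q$. Note that $\av{\psi q}=\av{\psi^{3}q}=0$. We compute three contributions to $\mathcal D$.

The contribution of $\psi_{3}$ is
\[
\av{(30\psi\nabla\psi_{3}-\Delta\psi_{3}\nabla\psi)\cdot J\nabla\chi}=-\av{q\,(\Delta+30)\psi_{3}}=15\av{\cL V_{3}\cdot J\nabla Q}=15\av{N_{3}\cdot J\nabla Q}.
\]
By \eqref{eq:pair1}, this equals $450\av{\Phi\psi q}-6300\av{\psi\nabla\Phi\cdot\nabla Q}$.

The contribution of $V_{2}$ is
\[
225\av{(\psi^{2}-2\Phi)\{\chi,\Phi\}}=-450\av{\Phi\psi q}.
\]

Finally, $2\nabla\psi\cdot\nabla\chi=(\Delta+60)(\psi\chi)$ and $2\dv(\psi\nabla\chi)=\Delta(\psi\chi)$. So the contribution of $\phi_{3}$ is
\[
\av{(\Delta\phi_{3}\nabla\psi-30\psi\nabla\phi_{3})\cdot\nabla\chi}=\tfrac12\av{\phi_{3}\,\Delta(\Delta+90)(\psi\chi)}.
\]
Here $2\psi\chi=(\Delta+2)\Phi_{\theta}$, and \eqref{eq:N3} gives $\Delta(\Delta+2)\phi_{3}=\dv N_{3}=420\{\psi,\Phi\}$. Since $(\Delta+90)\Phi=\psi^{2}+88\Phi$, this contribution equals $105\av{\{\psi,\Phi\}\,\partial_{\theta}(\psi^{2}+88\Phi)}$.

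Adding up, we get $\mathcal D=210(I_{1}-30I_{2})$, where
\[
I_{1}=\av{\{\psi,\Phi\}\,\partial_{\theta}(\tfrac12\psi^{2}+44\Phi)},\qquad I_{2}=\av{\psi\nabla\Phi\cdot\nabla Q}.
\]
We show in Appendix \ref{app} that
\begin{equation}\label{eq:I}
I_{1}=-\frac{50176}{3}\,\nu,\qquad I_{2}=-19968\,\nu,\qquad\text{where }\nu=\frac{125\cdot21\av{e^{2}}}{96577}.
\end{equation}
Hence $\mathcal D>0$.
\end{proof}

\subsection{Construction of a spiralling minimizer}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
By Lemmas \ref{lemm:branch} and \ref{lemm:drift}, $\gamma=t\gamma_{1}(t,\epsilon)$ with $\gamma_{1}$ analytic and $\gamma_{1}(0,0)\neq0$. Choose $t_{0},\epsilon_{0},\mu_{0}$ so that $\gamma_{1}\neq0$, $b\neq0$ and $\mu\leq-\mu_{0}$ on $[0,t_{0}]\times[0,\epsilon_{0}]$. Let $V$ be the corresponding zero of $\cG$, with $c=t^{3}\gamma_{1}$, and define $n$ by \eqref{eq:ansatz}.

Then $n$ is odd, solves \eqref{eq:EL}, and satisfies \eqref{eq:spiral} with $\tau=\epsilon t^{3}\gamma_{1}\neq0$. It is $Ct$-close to $h$, because $\|V\|_{C^{2}}\leq Ct$. It is not axially symmetric, because $\Pi\,\partial_{\theta}V=-5tb\,J\nabla f\neq0$.
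\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\beta_{0}$ be given by Theorem \ref{theo:min} for $\kappa_{*}=\frac1{16}$, and put $\Lambda_{0}=1+\max\{\beta_{0},\epsilon_{0}^{-1}\}$. Given $\Lambda$, let $\delta$ correspond to $\beta_{1}=\Lambda$. Choose $t_{1}\in(0,t_{0}]$ with $Ct_{1}\leq\delta$, and then $\eta\in(0,1)$ with $\frac1{15+\eta}\geq\frac1{15}-\mu_{0}t_{1}^{2}$.

Let the constants be as in the statement, normalized by $k_{1}=1$, and put $\epsilon=(k_{3}-k_{2})^{-1}\leq\epsilon_{0}$. By the intermediate value theorem, $k_{2}=\frac1{15}+t^{2}\mu(t,\epsilon)$ for some $t\in(0,t_{1})$. The solution $n$ of Proposition \ref{prop:exist} is a strict minimizer by Theorem \ref{theo:min}, and it has degree one since $|n-h|\leq\frac14$.

By \cite{HKL1}, a minimizer is real analytic near any point $a$ at which $\rho^{-1}\int_{B_{\rho}(a)}|\nabla n|^{2}\to0$ as $\rho\to0$. This holds at every $a\neq0$.

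By \eqref{eq:spiral}, the blow-ups at the origin are exactly the fields $(R_{\alpha})_{*}n$. As $n$ is not axially symmetric, they form a circle. If one of them were homogeneous, then so would be $n$, and \eqref{eq:spiral} would make $n$ axially symmetric.
\end{proof}

\appendix

\section{Computing the coefficients}\label{app}

Here we prove \eqref{eq:cubic} and \eqref{eq:I}. Put $y=z^{2}$ and $\psi=p+be$. Primes denote derivatives in $z$, and all decimals are exact. We have
\[
\psi^{2}=p^{2}+\tfrac12b^{2}s^{5}+2bpe+\tfrac12b^{2}s^{5}\cos10\theta.
\]
The formula
\begin{equation}\label{eq:lap}
\Delta\big(z^{j}s^{m/2}\cos m\theta\big)=\big(j(j-1)z^{j-2}-(j+m)(j+m+1)z^{j}\big)s^{m/2}\cos m\theta
\end{equation}
gives
\[
\Phi=F_{0}+b^{2}F_{1}+bGe-\tfrac1{216}b^{2}s^{5}\cos10\theta,
\]
where
\begin{align*}
F_{0}&=\tfrac14(-147y^{5}+315y^{4}-238y^{3}+70y^{2}-15y+15),\\
F_{1}&=\tfrac1{1512}(7y^{5}-45y^{4}+126y^{3}-210y^{2}+315y+63),\\
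G&=\tfrac16zs(7y-3).
\end{align*}
In the Fourier expansions in $\theta$, the coefficient of $e$ in $\psi^{3}$ is $b(3p^{2}+\frac34b^{2}s^{5})$. The coefficient of $e$ in $\Phi\psi$ is $b(E_{0}+b^{2}E_{1})$, where
\[
E_{0}=F_{0}+pG,\qquad E_{1}=F_{1}-\tfrac1{432}s^{5}.
\]

For a function $g(z)$, put $[g]=96577\av{s^{5}g}/\av{s^{5}}$, so that
\[
\av{ge^{2}}=\av{gf^{2}}=\frac{\av{e^{2}}}{96577}\,[g].
\]
The normalization $96577=23\cdot4199=13\cdot17\cdot19\cdot23$ clears denominators. Integration by parts gives $[y^{j}]=\frac{2j-1}{2j+11}[y^{j-1}]$, and hence
\[
\begin{array}{c|cccccccc}
j&0&1&2&3&4&5&6&7\\\hline
[y^{j}]&96577&7429&1485.8&437&161&69&33&17.16
\end{array}
\]
Every bracket below is evaluated by expanding in $y$ and using this table.

\subsection{The cubic term}
We have
\[
[p^{2}]=372416,\qquad[s^{5}]=70656,\qquad[E_{0}]=330464,\qquad[E_{1}]=\tfrac{47104}{9}.
\]
The coefficient of $be$ in $C_{0}(\psi)$ is therefore
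\[
\frac{36[p^{2}]-44[E_{0}]+b^{2}\big(9[s^{5}]-44[E_{1}]\big)}{96577}=\frac{640}{4199}\big(-77+\tfrac{248}9b^{2}\big).
\]
Direct integration gives
\[
\av{p^{2}}=\frac{64}{11},\qquad\frac{\av{e^{2}}}{\av{p^{2}}}=\frac2{63},\qquad\frac{\av{p^{4}}}{\av{p^{2}}}=\frac{64576}{4199},\qquad\frac{\av{p^{2}F_{0}}}{\av{p^{2}}}=\frac{9568}{4199}.
\]
The coefficient of $p$ in $C_{0}(\psi)$ is an affine function of $b^{2}$. Its constant term is
\[
\frac{12\cdot64576-44\cdot9568}{4199}=\frac{640}{4199}\cdot553.
\]
The map $C_{0}$ is the gradient of $3\av{\psi^{4}}-11\av{\psi^{2}\Phi}$ on $\mathcal K$. By equality of mixed derivatives, the coefficient of $b^{2}p$ is $\av{e^{2}}/\av{p^{2}}$ times that of $be$ at $b=0$. This is $-\frac{22}9\cdot\frac{640}{4199}$, which proves \eqref{eq:cubic}.

\subsection{The integral $I_{1}$}
From now on $b^{2}=21$. Put
\[
F=F_{0}+21F_{1}=\tfrac1{72}(-2639y^{5}+5625y^{4}-4158y^{3}+1050y^{2}+45y+333).
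\]
Differentiating, we find
\begin{align*}
\{\psi,\Phi\}&=5bM_{1}f+5b^{2}M_{2}\,s^{5}\sin10\theta,\\
\partial_{\theta}(\tfrac12\psi^{2}+44\Phi)&=-5b(p+44G)f-\tfrac{25}{54}b^{2}s^{5}\sin10\theta,
\end{align*}
where $p+44G=\frac z3(35y^{2}+10y-21)$ and
\begin{align*}
M_{1}&=Gp'-F'+\tfrac{35}{36}zs^{4}=\tfrac{2z}9(635y^{3}-777y^{2}+305y-35),\\
M_{2}&=-\tfrac12G'-\tfrac1{108}p'=\tfrac19(1-5y).
\end{align*}
The table gives $[M_{1}(p+44G)]=71680$ and $[s^{5}M_{2}]=6144$. Hence
\[
\frac{I_{1}}{\nu}=-\frac15\cdot71680-\frac{21}{54}\cdot6144=-\frac{50176}3.
\]

\subsection{The integral $I_{2}$}
We have $q=125(bq_{1}e+b^{2}zs^{4})$, with $q_{1}=-\frac15p'=-63y^{2}+42y-3$. By \eqref{eq:lap}, and since $\Delta g=(sg')'$ for $g=g(z)$,
\[
Q=125\big(bQ_{1}e+b^{2}Q_{0}(z)\big),\qquad Q_{1}=\tfrac1{50}(35y^{2}-30y+3),\qquad sQ_{0}'=-\tfrac1{10}s^{5}.
\]
We use \eqref{eq:pair2} for the summand $Q_{1}e$, and the identity $\nabla\Phi\cdot\nabla Q_{0}=-\frac1{10}s^{5}\Phi_{z}$ for the summand $Q_{0}$. This gives
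\[
\frac{I_{2}}{\nu}=-\big[(14Q_{1}+\tfrac12q_{1})E\big]-\tfrac12\big[Q_{1}(3p^{2}+\tfrac{63}4s^{5})\big]-\tfrac15\big[pF'+\tfrac{21}2(s^{5}G'-5zs^{4}G)\big],
\]
where $14Q_{1}+\frac12q_{1}=-21.7y^{2}+12.6y-0.66$ and
\[
E=E_{0}+21E_{1}=\tfrac1{144}(-15855y^{5}+38095y^{4}-32102y^{3}+10670y^{2}-955y+659).
\]
The required values are
\begin{gather*}
[E]=\tfrac{1321120}3,\qquad[yE]=\tfrac{105760}3,\qquad[y^{2}E]=7289.6,\\
[Q_{1}p^{2}]=7077.888,\qquad[Q_{1}s^{5}]=2654.208,\\
[pF']=139622.4,\qquad[s^{5}G'-5zs^{4}G]=-16588.8.
\end{gather*}
Therefore $I_{2}/\nu=4638.72-31518.72+6912=-19968$. This completes the proof of \eqref{eq:I}.

\end{document}
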